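# C\*-simplicity and recurrent subalgebras without amenability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Amrutam and Jiang proved that a countable group $\Gamma$ is C\*-simple if and only if every amenable subalgebra of $L(\Gamma)$ has conjugates converging to $\mathbb C$. We extend this theorem to all subalgebras. If $\Gamma$ is C\*-simple, the conditional expectation onto any subalgebra of $L(\Gamma)$ has conjugates converging to a Fourier multiplier, and every uniformly recurrent subalgebra is the algebra of a subgroup. The same argument shows that if $\Gamma$ has trivial amenable radical, then every invariant random subalgebra comes from an invariant random subgroup. In particular, every invariant subalgebra comes from a normal subgroup, as conjectured by Chifan, Das and Sun.

## 1. Introduction

All groups are countable, and subalgebras are unital von Neumann subalgebras. The subalgebras of $L(\Gamma)$ carry the Effros–Maréchal topology: $M_n\to M$ if $\|E_{M_n}(a)-E_M(a)\|_2\to0$ for all $a$. The group $\Gamma$ acts by conjugation, and $M$ is *confined* if $\mathbb C$ is not in its orbit closure.

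Let $\mathrm{UCP}(\Gamma)$ be the compact metrizable space of trace-preserving unital completely positive maps on $L(\Gamma)$, with the point-ultraweak topology and the action $s\cdot\Phi=\mathrm{Ad}\,\lambda_s\circ\Phi\circ\mathrm{Ad}\,\lambda_s^*$. The map $M\mapsto E_M$ is an equivariant topological embedding into this space (see [AGHJ]). A normalized positive definite function $\psi$ on $\Gamma$ defines the *Fourier multiplier* $m_\psi(\lambda_g)=\psi(g)\lambda_g$. We call $\psi$ *tempered* if it extends to a state on $C_r^*(\Gamma)$.

A point $z$ of a $G$-space is *uniformly recurrent* if, for every neighbourhood $U$ of $z$, there is a finite $T\subset G$ with $Tsz\cap U\neq\emptyset$ for all $s\in G$. In a compact space this means that the orbit closure of $z$ is minimal. A URS is a minimal closed invariant set of subgroups.

### Known results

Kennedy [Ke] proved that $\Gamma$ is C\*-simple if and only if it has no nontrivial amenable URS. Amrutam and Jiang [AJ] proved that this holds if and only if no amenable subalgebra of $L(\Gamma)$ is confined. Amrutam, Fima and Jiang [AFJ] extended this to amenable intermediate algebras $B\subset M\subset B\rtimes\Gamma$, and gave a version for stabilizers of minimal actions. These theorems concern only amenable subalgebras.

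Non-amenable subalgebras have been classified under other recurrence hypotheses, for particular classes of groups. A group has the *ISR property* if every invariant subalgebra of $L(\Gamma)$ is $L(N)$ for a normal subgroup $N$. This is known, among others, for:

- higher rank lattices with trivial centre [KP];
- torsion-free non-amenable hyperbolic groups [AJ2], and i.c.c. acylindrically hyperbolic groups [CDS];
- groups with trivial amenable radical and non-factorizable regular character [DJ];
- mixed-identity-free groups [AKP].

Chifan, Das and Sun [CDS, §5.2] conjectured that every group with trivial amenable radical $\mathrm{Rad}(\Gamma)$ has the ISR property. For such groups, *amenable* invariant random subalgebras are trivial [AHO].

Amrutam, Glasner, Hartman and Jiang [AGHJ] showed that invariant probability measures on $\mathrm{UCP}(\Gamma)$ are supported on Fourier multipliers in two cases. These are finite products of acylindrically hyperbolic groups with trivial amenable radical, and finite products of mixed-identity-free groups (which may be amenable). In the first case they also treat maps that are recurrent under each cyclic subgroup. They also classified the invariant random subalgebras for certain higher rank $S$-arithmetic groups.

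### New results

**Theorem A.** *Let $\Gamma$ be C\*-simple.*

1. *Every uniformly recurrent $\Phi\in\mathrm{UCP}(\Gamma)$ is a Fourier multiplier.*
2. *For every subalgebra $M\subset L(\Gamma)$, there are $s_n\in\Gamma$ and a positive definite $\psi:\Gamma\to[0,1]$ such that*
$$E_{\lambda_{s_n}M\lambda_{s_n}^*}(\lambda_g)\longrightarrow\psi(g)\lambda_g\quad\text{ultraweakly, for all }g\in\Gamma .$$
*If $M$ is confined, then $\psi$ is not tempered. If $M$ is amenable, one can take $\psi=\delta_e$, that is, $\lambda_{s_n}M\lambda_{s_n}^*\to\mathbb C$.*
3. *Every uniformly recurrent subalgebra of $L(\Gamma)$ is $L(H)$ for a subgroup $H$ belonging to a URS. Thus the compact minimal invariant sets of subalgebras are exactly the images of the URSs.*

The last assertion of (2) is the main implication of the theorem of [AJ]. Statement (2) still characterizes C\*-simplicity, since it fails for $L(H)$ when $H$ lies in a nontrivial amenable URS.

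The convergence in (2) cannot be improved to $\|\cdot\|_2$-convergence. Let $M\subset L(\mathbb F_2)$ be the fixed algebra of the automorphism exchanging the generators $a,b$. Then every limit has $\psi(a)=1/2$ by [AJ], whereas a $\|\cdot\|_2$-limit of conditional expectations is idempotent. Statement (3) fails for some locally finite i.c.c. groups [AFJ].

**Theorem B.** *Let $\Gamma$ be any group and $\nu$ an invariant Borel probability measure on $\mathrm{UCP}(\Gamma)$. Then $\nu$-almost every $\Phi$ satisfies*
$$\Phi(\lambda_g)\in L(\mathrm{Rad}(\Gamma))\,\lambda_g\qquad(g\in\Gamma).$$
*If $\mathrm{Rad}(\Gamma)$ is trivial, then every invariant random subalgebra of $L(\Gamma)$ is $L(H)$ for an invariant random subgroup $H$, and $\Gamma$ has the ISR property.*

The results extend to crossed products with arbitrary coefficients.

**Theorem C.** *Let a C\*-simple group $\Gamma$ act, preserving the trace, on a tracial von Neumann algebra $B$ with separable predual. Let $B\subset M\subset B\rtimes\Gamma$, and let $u_g$ denote the canonical unitaries.*

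1. *There are $\Gamma$-conjugates $M_n$ of $M$ with $\|E_B(E_{M_n}(u_g)u_h^*)\|_2\to0$ for all $g\ne h$. If $M$ is amenable relative to $B$, one can arrange that $M_n\to B$.*
2. *If $M$ is uniformly recurrent, there are central projections $z_g\in B$ with $E_M(u_g)=z_gu_g$. If moreover $B$ is a factor, then $M=B\rtimes H$ for a subgroup $H$.*

*If we assume only that $\mathrm{Rad}(\Gamma)$ is trivial, the conclusion of (2) holds almost surely for every invariant random intermediate subalgebra.*

All three theorems follow from one inequality. Write $g^s=s^{-1}gs$. For $x=(g,h)\in G\times G$ put
$$x^s=(g^s,h^s),\qquad c(x)=gh^{-1}.$$
The group $G$ acts on functions on $G\times G$ by $(s\cdot K)(x)=K(x^s)$. Function spaces carry the pointwise topology. A positive definite $K$ on $G\times G$ is *normalized* if $K(e,e)=1$. It is *admissible* if, for some constant $\kappa$, both $\kappa\delta_e-K(\cdot,e)$ and $\kappa\delta_e-K(e,\cdot)$ are positive definite on $G$.

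**Theorem D.** *Let $\Gamma$ be any group, and let $K_0$ be a normalized, admissible, uniformly recurrent function on $\Gamma\times\Gamma$. For every finitely supported probability measure $\mu$ on $\Gamma\times\Gamma$ there is an amenable subgroup $A\le\Gamma$ such that*
$$\sum_x\mu(x)|K_0(x)|^2\le\mu\{x:c(x)\in A\}.$$

The proof is an energy increment argument. We nearly maximize the left side over uniformly recurrent functions on all subgroups of $\Gamma$. A suitably chosen near-maximizer has no large positive definite summand supported on a proper subgroup. Non-amenability allows us to produce such a summand by successive conjugations.

The description of completely positive maps by functions on $\Gamma\times\Gamma$ is the one used in [AGHJ]. The boundary argument in Lemma 3 is due to [BKKO, Ha, Ke].

## 2. Preliminaries

We use the following elementary facts throughout.

**Recurrence.** Every compact orbit closure contains a uniformly recurrent point. Continuous equivariant maps preserve uniform recurrence.

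**Subgroups.** The space of subgroups of $G$ is compact under pointwise convergence of indicator functions. If $G$ is finitely generated, a limit of proper subgroups is proper.

Any sequence of automorphisms $\alpha_n$ of $G$ has a subsequence along which, for each $g$, the sequence $\alpha_n(g)$ is either eventually constant or eventually leaves every finite set. The elements $g$ of the first kind form a subgroup.

**Coefficients.** For a unitary representation $\pi$ of $G\times G$, write $K_{\eta,\xi}(x)=\langle\pi(x)\eta,\xi\rangle$ and $K_\xi=K_{\xi,\xi}$. Applying $\pi(s,s)$ to both vectors replaces $K_{\eta,\xi}$ by $s\cdot K_{\eta,\xi}$.

Given triples $(\pi_n,\xi_n,\eta_n)$ with unit vectors, the functions $K_{\xi_n},K_{\eta_n},K_{\eta_n,\xi_n}$ converge along a subsequence to the corresponding functions of a *limit triple* $(\pi,\xi,\eta)$. It is obtained by taking an ultraproduct.

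**Admissibility.** Admissibility with a fixed constant $\kappa$ is preserved by restriction to subgroups, conjugation in either variable, pointwise limits, and passage to a summand in a sum of positive definite functions.

If $K=K_\xi$ is normalized and admissible, the Gram matrices of $(\pi(g,e)\xi)_g$ and $(\pi(e,h)\xi)_h$ are bounded by $\kappa$. Hence
$$\sup_h\sum_g|K(g,h)|^2\le\kappa,\qquad \sup_g\sum_h|K(g,h)|^2\le\kappa. \tag{1}$$

**Neumann's lemmas.** If a group is a finite union of cosets of subgroups, one of these subgroups has finite index [N2]. This implies the *separation lemma*: if $H$ acts on a set, $E$ and $F$ are finite subsets, and every point of $F$ has infinite orbit, then $hE\cap F=\emptyset$ for some $h\in H$.

We write $\mathrm{FC}(G)$ for the normal subgroup of elements with finite conjugacy class. It is amenable. A torsion-free group with finite conjugacy classes is abelian [N1].

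## 3. Two lemmas on groups

**Lemma 1.** *Let $D\le G$ and $\Omega=G/D$, with base point $o=D$. Suppose there are finite sets $S\subset G$ and $Y\subset\Omega$ such that*
$$\{b\in S:b^so\in Y\}\ \text{ generates }G\text{ for every }s\in G. \tag{2}$$
*Then every finitely generated subgroup of $[G,G]$ has finite orbits on $\Omega$.*

*Proof.* Write $z\preceq w$ if the orbit of $w$ under the stabilizer $G_z$ is finite. This is a $G$-invariant preorder on $\Omega$.

*Step 1: discarding infinite orbits.* Let $Y_0$ be the union of the finite $D$-orbits that meet $Y$. Put $\mathrm{Out}(so)=sY_0$. This assigns a finite set to each point of $\Omega$, equivariantly. We claim that for every $z$ the set
$$S_z=\{b\in S:bz\in\mathrm{Out}(z)\}$$
generates $G$.

Let $z=so$. By the separation lemma, there is $d\in D$ such that $d^{-1}s^{-1}Sz$ misses $Y\setminus Y_0$. If $b\in S$ and $b^{sd}o=d^{-1}s^{-1}bz$ lies in $Y$, it therefore lies in $Y_0$, and so $b\in S_z$. The claim follows from (2) applied to $sd$.

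*Step 2: every stabilizer has finite orbits.* For $u\preceq z$, let
$$W(u,z)=\{w\in\mathrm{Out}(u):w\preceq z\}.$$
Choose a pair $u\preceq z$ for which $|W(u,z)|$ is maximal. Define
$$F=\{v\in Sz\cup S^{-1}z:z\not\preceq v\},$$
$$E=\{gz:g\in G,\ gu\in\mathrm{Out}(u)\}\cup\{g^{-1}z:g\in G,\ gu\in W(u,z)\}.$$

The set $E$ is finite. Indeed, if $g_0u=w$, then $\{g:gu=w\}=g_0G_u=G_wg_0$. The set $g_0G_uz$ is finite, and $g_0^{-1}G_wz$ is finite when $w\preceq z$.

For $h\in G_z$, replacing $u$ by $hu$ preserves maximality and replaces $E$ by $hE$. By the separation lemma, we may assume that $E\cap F=\emptyset$.

Let $b\in S_u$. Then $bz\in E$, so $z\preceq bz$. Thus $u\preceq bz$ and $W(u,z)\subset W(u,bz)$, and maximality forces equality. Since $bu\in\mathrm{Out}(u)$ and $bu\preceq bz$, it follows that $bu\in W(u,z)$. Hence $b^{-1}z\in E$. This gives $z\preceq b^{-1}z$, that is, $bz\preceq z$.

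The subgroup $\{g:z\preceq gz\preceq z\}$ therefore contains $S_u$, so it equals $G$. Thus $v\preceq w$ for all $v,w\in\Omega$.

*Step 3: each conjugacy class lies in finitely many left cosets of $D$.* Join each $z$ by an edge to each point of $\mathrm{Out}(z)$. This graph is $G$-invariant and has finitely many orbits of oriented edges. By Step 2 it is locally finite.

Let $\ell(g)$ be the largest word length of $g$ with respect to a generating subset of $S$. The elements of $S_z$ generate $G$ and move $z$ by at most one, so $\mathrm{dist}(z,gz)\le\ell(g)$ for every $z$. Consequently $\mathrm{dist}(o,g^so)\le\ell(g)$ for all $s$, and $\{g^so:s\in G\}$ is finite.

*Step 4: conclusion.* This step is a version of Dietzmann's argument; compare Trofimov's work on bounded automorphisms [Tr]. Call $g$ *elliptic* if all its orbits on $\Omega$ are finite. By Step 2, the elements of $D$ are elliptic.

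Let $C$ be a symmetric finite union of conjugacy classes of elliptic elements. By Step 3, $Co=\{a_1o,\dots,a_no\}$ for some $a_i\in C$. Since $C^{k-1}a_i=a_iC^{k-1}$, induction shows that every point of $C^ko$ has the form $a_{i_1}\cdots a_{i_k}o$.

For a given point, take the lexicographically least such sequence $(i_1,\dots,i_k)$. If $i_r>i_{r+1}$, then
$$a_{i_r}a_{i_{r+1}}\cdots a_{i_k}o\in a_{i_{r+1}}C^{k-r}o$$
would give a smaller sequence. So the sequence is nondecreasing, and
$$\langle C\rangle o\subset\langle a_1\rangle\cdots\langle a_n\rangle o .$$
The right side is finite because the $a_i$ are elliptic. As $\langle C\rangle$ is normal, all its orbits are finite.

It follows that the elliptic elements form a normal subgroup $N\supset D$ whose finitely generated subgroups have finite orbits. An element with a nonzero elliptic power is elliptic, so $G/N$ is torsion-free. By Step 3, $G/N$ has finite conjugacy classes. Hence $G/N$ is abelian and $[G,G]\le N$. ∎

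**Lemma 2.** *Let $G=\bigcup_{t\in T}\Sigma_t$ be a finite cover. For each $t$, let $C_t\subset G$ be a finite set generating a non-amenable group. Then there are a finitely generated $\Lambda\le[G,G]$, an index $t$, an element $c\in C_t$ and a sequence $s_j\in\Sigma_t$ such that the elements $c_j=c^{s_j}$ satisfy*
$$c_j^{-1}c_l\in\Lambda\setminus\mathrm{FC}(\Lambda)\qquad(j\ne l). \tag{3}$$

*Proof.* For each $t$, choose a finitely generated non-amenable subgroup $H_t$ of the commutator subgroup of $\langle C_t\rangle$. Choose $r\ge1$ so that each $H_t$ is generated by words of length at most $r$ in $C_t^{\pm1}$. Let $H=\langle H_t:t\in T\rangle$.

Let $\Lambda$ be generated by the groups $uHu^{-1}$, where $u$ runs over the words of length at most $r$ in $\bigcup_tC_t^{\pm1}$. Then $\Lambda$ is finitely generated and $H\le\Lambda\le[G,G]$. Put $Z=\mathrm{FC}(\Lambda)$.

For $c\in C_t$ and $s\in H$, we have $c^s=c\,(c^{-1}s^{-1}c)\,s\in c\Lambda$. So it suffices to find $t$ and $c\in C_t$ for which $\{c^sZ:s\in\Sigma_t\cap H\}$ is infinite. Suppose all these sets are finite.

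The group $H$ normalizes $Z$, so it acts by conjugation on the coset space $G/Z$. By assumption, $\Sigma_t\cap H$ is covered by finitely many cosets of the stabilizer
$$H^{(t)}=\{s\in H:c^s\in cZ\text{ for all }c\in C_t\}.$$
By Neumann's lemma, some $H^{(t)}$ has finite index in $H$. Fix this $t$.

Let $V\le G$ consist of the elements that commute with a finite index subgroup of $H$. For each word $u$ as above, $uHu^{-1}\le\Lambda$ implies $u^{-1}Zu\le V$.

Let $w=g_1\cdots g_k$ be one of the chosen generators of $H_t$, with $g_i\in C_t^{\pm1}$ and $k\le r$. For $s\in H^{(t)}$ there are $f_0,\dots,f_k\in Z$ such that
$$w^s=f_0g_1f_1\cdots g_kf_k=w\prod_{i=0}^ku_i^{-1}f_iu_i,\qquad u_i=g_{i+1}\cdots g_k .$$
Hence $w^{-1}w^s\in V\cap H=\mathrm{FC}(H)$. Thus the image of $H_t$ in $H/\mathrm{FC}(H)$ lies in $\mathrm{FC}(H/\mathrm{FC}(H))$. This makes $H_t$ amenable, a contradiction. ∎

## 4. Proof of Theorem D

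Let $Q$ be the support of $\mu$, and put $\beta_0=\sum_x\mu(x)|K_0(x)|^2$. We may assume that $\beta_0>0$.

### Step 1. An extremal problem

For $P\subset Q$, define
$$\beta(P)=\sup\sum_{x\in P}\mu(x)|K(x)|^2 .$$
The supremum is over all subgroups $G\le\Gamma$ with $P\subset G\times G$, and all normalized admissible $K$ on $G\times G$ that are uniformly recurrent under $G$. Then $\beta(P)\le\mu(P)$ and $\beta(Q)\ge\beta_0$.

Fix $P\subset Q$ minimal under inclusion with $\beta:=\beta(P)\ge\beta_0$. Then $P\ne\emptyset$ and $\mu(P)\ge\beta_0$. **It suffices to prove that $\langle c(P)\rangle$ is amenable.**

Define $\gamma\in(0,\tfrac12]$ by
$$2\gamma=\min_{x\in P}\big(\beta-\beta(P\setminus\{x\})\big).$$
For a function $K$ on $G\times G$ and $u\in\Gamma$ with $P^u\subset G\times G$, put
$$J^u(K)=\sum_{x\in P}\mu(x)|K(x^u)|^2 .$$
Call $u$ *good for* $K$ if $J^u(K)\ge\beta-\gamma^2$. This is a closed condition on $K$. For $s\in G$, the element $u$ is good for $s\cdot K$ exactly when $us$ is good for $K$.

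Suppose $K$ is normalized, admissible and uniformly recurrent under $G$. Then $x\mapsto K(x^u)$ has the same properties for the group $uGu^{-1}$. It competes in the suprema defining $\beta(P)$ and each $\beta(P\setminus\{x\})$. Therefore
$$J^u(K)\le\beta, \tag{4}$$
and, if $u$ is good for $K$,
$$\mu(x)|K(x^u)|^2\ge2\gamma-\gamma^2>\gamma\qquad(x\in P). \tag{5}$$

### Step 2. Choosing the group

For a finite $T\subset\Gamma$, let $G_T$ be the group generated by both coordinates of all elements of the sets $P^t$, $t\in T$. Call $T$ *sufficient* if there is a nonempty compact minimal $G_T$-invariant set $X$ of normalized admissible functions on $G_T\times G_T$ such that every $K\in X$ has a good element in $T$.

We use the following criterion. Suppose $K$ is normalized and admissible on $G\times G$, where $G_T\le G$, and that $s\cdot K$ has a good element in $T$ for every $s\in G_T$. Then $T$ is sufficient: restrict $K$ to $G_T\times G_T$ and take a minimal subset of its orbit closure.

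Sufficient sets exist. Choose $(G,K)$ in the definition of $\beta$ with $J^e(K)>\beta-\gamma^2$. Uniform recurrence, applied to this open condition, gives a finite $T\subset G$ satisfying the criterion.

Fix a sufficient $T$ of least cardinality and a corresponding set $X$. From now on $G=G_T$, a finitely generated group.

**Claim 1.** *For every $K\in X$, the coordinates of the sets $P^u$, with $u\in TG$ good for $K$, generate $G$.*

*Proof.* Let $H$ be the group they generate, and let $T'=\{t\in T:P^t\subset H\times H\}$. For $s\in H$, some $t\in T$ is good for $s\cdot K$. Then $ts$ is good for $K$, so $P^{ts}\subset H\times H$, and hence $t\in T'$. Since $G_{T'}\le H$, the criterion shows that $T'$ is sufficient. Thus $T'=T$ and $H=G$. ∎

### Step 3. The energy increment

Let $\mathcal Y$ be the set of all functions $K_\eta$, where $\xi,\eta$ are unit vectors in a unitary representation of $G\times G$ satisfying
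$$K_\xi\in X,\qquad|\langle\xi,\eta\rangle|^2\ge\gamma. \tag{6}$$
The set $\mathcal Y$ is $G$-invariant. Taking limit triples shows that it is compact.

**Claim 2.** *If $D\le G$ and some element of $\mathcal Y$ is supported in $D\times D$, then $D$ satisfies the hypothesis of Lemma 1.*

*Proof.* Let $(\pi,\xi,\eta)$ satisfy (6), with $K_\eta$ supported in $D\times D$. Let $\mathcal H_0$ be the closed span of $\pi(D\times D)\eta$. The spaces $\pi(x)\mathcal H_0$ belonging to distinct left cosets of $D\times D$ are orthogonal. By Bessel's inequality, $K_{\eta,\xi}(x)\to0$ as $x$ leaves every finite union of these cosets. The same is trivially true of $K_\eta$.

Suppose the hypothesis of Lemma 1 fails. Take finite sets $S_n\uparrow G$ and $Y_n\uparrow G/D$. There are $s_n\in G$ such that
$$D_n=\langle b\in S_n:b^{s_n}D\in Y_n\rangle\ne G .$$
Along a subsequence, $D_n$ converges to a proper subgroup $D_\infty$. If $g\notin D_\infty$, then $g^{s_n}D\notin Y_n$ for all large $n$.

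Let $(\pi',\xi',\eta')$ be a limit triple of $(\pi,\pi(s_n,s_n)\xi,\pi(s_n,s_n)\eta)$. It satisfies (6), and both $K_{\eta'}$ and $K_{\eta',\xi'}$ are supported in $D_\infty\times D_\infty$.

Let $\xi_1$ be the projection of $\xi'$ onto the cyclic subrepresentation generated by $\eta'$. Let $\mathcal H_1$ be the closed span of $\pi'(D_\infty\times D_\infty)\eta'$. For $x\notin D_\infty\times D_\infty$, the vector $\pi'(x)\eta'$ is orthogonal to both $\mathcal H_1$ and $\xi'$. Hence $\xi_1\in\mathcal H_1$, and $K_{\xi_1}$ is supported in $D_\infty\times D_\infty$. We obtain positive definite functions $K_1=K_{\xi_1}$ and $K_2=K_{\xi'-\xi_1}$ with the following properties:

- $K:=K_1+K_2$ belongs to $X$;
- $\theta:=K_1(e,e)\ge\gamma$;
- $K_1$ is supported in $D'\times D'$ for some proper subgroup $D'<G$.

These properties hold throughout the orbit closure of the pair $(K_1,K_2)$, because limits of proper subgroups of $G$ are proper. We may therefore assume that the pair is uniformly recurrent.

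By Claim 1, there are $u\in TG$ good for $K$ and $x_0\in P$ with $x_0^u\notin D'\times D'$. Then $K_1(x_0^u)=0$, while $K(x_0^u)\ne0$ by (5). In particular $K_2\ne0$, so $\theta<1$.

The functions $k_1=K_1/\theta$ and $k_2=K_2/(1-\theta)$ are normalized, admissible and uniformly recurrent. Apply (4) to them, and use the variance identity for the quadratic form $J^u$:
$$
\begin{aligned}
\beta&\ge\theta J^u(k_1)+(1-\theta)J^u(k_2)\\
&=J^u(K)+\theta J^u(k_1-K)+(1-\theta)J^u(k_2-K)\\
&\ge\beta-\gamma^2+\theta\,\mu(x_0)|K(x_0^u)|^2\\
&>\beta .
\end{aligned}
$$
The last inequality uses $\theta\ge\gamma$ and (5). This is a contradiction. ∎

### Step 4. Contradicting non-amenability

Suppose that $\langle c(P)\rangle$ is not amenable. Fix $K\in X$, and write $K=K_\xi$ in its GNS representation $\pi$. Apply Lemma 2 with
$$C_t=c(P^t)=c(P)^t,\qquad\Sigma_t=\{s\in G:ts\text{ is good for }K\}.$$
We obtain a finitely generated $\Lambda\le[G,G]$ and pairs $(a_j,b_j)=x^{ts_j}$, with $x\in P$ and $s_j\in\Sigma_t$, such that $c_j=a_jb_j^{-1}$ satisfy (3). By (5), $|K(a_j,b_j)|^2>\gamma$.

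*Restricting the first variable.* Pass to a subsequence so that, for each $g\in G$, the sequence $c_jgc_j^{-1}$ is eventually constant or tends to infinity. Let $R$ be the subgroup on which it is eventually constant. Put
$$\xi_j=\pi(b_j,b_j)\xi,\qquad\eta_j=\pi(c_j^{-1},e)\xi .$$
Since $c_jb_j=a_j$, we have
$$K_{\xi_j}=b_j\cdot K\in X,\qquad\langle\xi_j,\eta_j\rangle=K(a_j,b_j),\qquad K_{\eta_j}(g,h)=K(c_jgc_j^{-1},h).$$
Thus $K_{\eta_j}\in\mathcal Y$. Let $L\in\mathcal Y$ be a limit point of these functions. It is admissible, and by (1) it is supported in $R\times G$.

The subgroup $R$ has the following property.

> (†) For every finite subset $F$ of the subgroup, the centralizer of $F$ in $\Lambda$ has infinite image in $\Lambda/\mathrm{FC}(\Lambda)$.

Indeed, for a fixed large $j$, the elements $c_j^{-1}c_l$ with $l>j$ commute with $F$. By (3) they lie in $\Lambda$ and are distinct modulo $\mathrm{FC}(\Lambda)$.

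*Passing to a maximal subgroup.* Let $\mathcal C$ be the closure of $\{sRs^{-1}:s\in\Lambda\}$. Each finite subset of a member of $\mathcal C$ lies in a $\Lambda$-conjugate of $R$, so all members of $\mathcal C$ satisfy (†). The set $\mathcal C$ is closed under unions of chains. By Zorn's lemma it has an element $R^*$ that is maximal under inclusion.

Taking a limit of $\Lambda$-conjugates of $L$, we obtain an admissible $L^*\in\mathcal Y$ supported in $R^*\times G$.

*Restricting the second variable.* By (†), there are $v_n\in\Lambda$, pairwise distinct modulo $\mathrm{FC}(\Lambda)$, such that each element of $R^*$ commutes with $v_n$ for all large $n$. Every limit point of $v_nR^*v_n^{-1}$ lies in $\mathcal C$ and contains $R^*$. By maximality,
$$v_nR^*v_n^{-1}\to R^* .$$

Pass to a subsequence so that $v_n\cdot L^*$ converges to some $L'\in\mathcal Y$, and so that each sequence $h^{v_n}$ is eventually constant or tends to infinity. Let $D\supset R^*$ be the subgroup of those $h\in G$ for which it is eventually constant. Consider
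$$L'(g,h)=\lim_nL^*(g^{v_n},h^{v_n}).$$
If $g\notin R^*$, then $g^{v_n}\notin R^*$ for large $n$, so the limit is zero. If $g\in R^*$ and $h\notin D$, then $g^{v_n}=g$ for large $n$ and $h^{v_n}\to\infty$, so the limit is zero by (1). Hence $L'$ is supported in $D\times D$.

By Claim 2 and Lemma 1, $\Lambda\cap D$ has finite index in $\Lambda$. In particular it is finitely generated. For all large $m,n$, conjugation by $v_m$ and by $v_n$ therefore agree on $\Lambda\cap D$. So $v_mv_n^{-1}$ centralizes a finite index subgroup of $\Lambda$, and lies in $\mathrm{FC}(\Lambda)$. This contradicts the choice of the $v_n$.

Thus $\langle c(P)\rangle$ is amenable, and Theorem D is proved. ∎

## 5. Proofs of Theorems A, B and C

### The Furstenberg boundary

The action of $\Gamma$ on its Furstenberg boundary $\partial_F\Gamma$ is minimal and strongly proximal. Its kernel is $\mathrm{Rad}(\Gamma)$ [Fu]. It is free if and only if $\Gamma$ is C\*-simple [KK, BKKO].

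**Lemma 3.** *If $\varphi$ is tempered and $y\in\partial_F\Gamma$, then some limit of conjugates of $\varphi$ is supported in the stabilizer $\Gamma_y$.*

*Proof.* Extend $\varphi$ to a state on $C(\partial_F\Gamma)\rtimes_r\Gamma$. By strong proximality and minimality, some limit $\omega$ of its conjugates restricts to evaluation at $y$ on $C(\partial_F\Gamma)$. This subalgebra then lies in the multiplicative domain of $\omega$. Hence $f(y)\omega(\lambda_g)=\omega(f\lambda_g)=\omega(\lambda_g)f(gy)$ for all continuous $f$. So $\omega(\lambda_g)=0$ when $gy\ne y$. ∎

**Proposition 4.** *Let $K$ be normalized and admissible on $\Gamma\times\Gamma$, and let $y\in\partial_F\Gamma$. The orbit closure of $K$ contains a function supported in $\{(g,h):gh^{-1}\in\Gamma_y\}$. Consequently:*

(a) *if $\Gamma$ is C\*-simple and $K$ is uniformly recurrent, then $K$ is supported on the diagonal;*

(b) *if $K$ is invariant, then $K(g,h)=0$ unless $gh^{-1}\in\mathrm{Rad}(\Gamma)$.*

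*Proof.* Passing to a point of the orbit closure, we may assume that $K$ is uniformly recurrent. Let $\mathcal T$ be the compact convex set of pointwise nonnegative tempered functions. It contains $1_A$ for every amenable subgroup $A$. For each finite nonempty $Q\subset\Gamma\times\Gamma$, Theorem D gives
$$\min_{\mu\in\mathrm{Prob}(Q)}\ \max_{\varphi\in\mathcal T}\ \sum_x\mu(x)\big(\varphi(c(x))-|K(x)|^2\big)\ge0 .$$
By the minimax theorem, one $\varphi\in\mathcal T$ satisfies $\varphi(c(x))\ge|K(x)|^2$ for all $x\in Q$. By compactness, there is $\varphi\in\mathcal T$ with
$$|K(g,h)|^2\le\varphi(gh^{-1})\qquad(g,h\in\Gamma).$$
This inequality survives simultaneous conjugation and passage to limits. Lemma 3 now gives the first assertion.

For (a), $\Gamma_y$ is trivial. The functions supported on the diagonal form a closed invariant set. It meets the minimal orbit closure of $K$, and so contains $K$. For (b), apply the first assertion to every $y$ and use $\bigcap_y\Gamma_y=\mathrm{Rad}(\Gamma)$. ∎

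### Admissible functions from operator algebras

Let $F_1,F_2$ be functions from a group to a tracial von Neumann algebra such that all matrices $\mathbf F_k=[F_k(x_i^{-1}x_j)]_{i,j}$ are positive. Then $x\mapsto\tau(F_1(x)F_2(x)^*)$ is positive definite. Indeed, for a scalar diagonal matrix $\alpha=\mathrm{diag}(\alpha_i)$,
$$\sum_{i,j}\bar\alpha_i\alpha_j\,\tau\big(F_1(x_i^{-1}x_j)F_2(x_i^{-1}x_j)^*\big)=(\mathrm{Tr}\otimes\tau)(\alpha^*\mathbf F_1\alpha\,\mathbf F_2)\ge0. \tag{7}$$

For $\Phi\in\mathrm{UCP}(\Gamma)$, put
$$K_\Phi(g,h)=\tau(\Phi(\lambda_g)\lambda_h^*).$$
This is positive definite by (7). Since $\Phi$ is unital and trace-preserving, $K_\Phi(\cdot,e)=K_\Phi(e,\cdot)=\delta_e$. So $K_\Phi$ is normalized and admissible. The map $\Phi\mapsto K_\Phi$ is continuous and equivariant, and $K_\Phi$ is supported on the diagonal exactly when $\Phi$ is a Fourier multiplier.

We also need a standard observation. Let $B\subset M\subset N=B\rtimes\Gamma$. Recall that $M$ is *amenable relative to* $B$ if $L^2(N)$ is weakly contained in $L^2(N)\otimes_BL^2(N)$ as an $N$-$M$-bimodule (see [PV, §2]). For $B=\mathbb C$, this is amenability of $M$.

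**Lemma 5.** *If $M$ is amenable relative to $B$, then $\varphi_M(g)=\|E_M(u_g)\|_2^2$ is tempered.*

*Proof.* Let $\mathcal K=L^2(N)\otimes_ML^2(N)$. Tensoring the defining weak containment over $M$ with $L^2(N)$ shows that the $N$-$N$-bimodule $\mathcal K$ is weakly contained in
$$L^2(N)\otimes_B\mathcal K=\bigoplus_{a\in\Gamma}u_a\otimes\mathcal K .$$
The representation $\zeta\mapsto u_g\zeta u_g^*$ permutes these summands freely, so it is a multiple of the regular representation. The function $\varphi_M$ is the coefficient of the corresponding representation on $\mathcal K$ at $1\otimes1$. ∎

### Proof of Theorem A

(1) Apply Proposition 4(a) to $K_\Phi$.

(2) The orbit closure of $E_M$ in $\mathrm{UCP}(\Gamma)$ contains a uniformly recurrent point. By (1), it is a multiplier $m_\psi$. The function $\psi$ is a limit of conjugates of $\varphi_M(g)=K_{E_M}(g,g)$, so it takes values in $[0,1]$.

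If $\psi$ is tempered, Lemma 3 and freeness of the boundary action put $\delta_e$ in its orbit closure. Then $m_{\delta_e}=E_{\mathbb C}$ lies in the orbit closure of $E_M$, so $M$ is not confined. If $M$ is amenable, then $\varphi_M$ is tempered by Lemma 5. Hence $\psi$ is tempered, and the preceding argument applies.

(3) By (1), $E_M=m_\psi$. Idempotence gives $\psi^2=\psi$. Hence $\psi=1_H$, where $H=\{g:\lambda_g\in M\}$ is a subgroup, and $M=L(H)$. The map $H\mapsto L(H)$ is an equivariant topological embedding of the compact space of subgroups, so $H$ belongs to a URS. The last assertion follows because every point of a compact minimal set is uniformly recurrent. ∎

### Proof of Theorem B

The function
$$K(g,h)=\int|K_\Phi(g,h)|^2\,d\nu(\Phi)$$
is positive definite and invariant, and $K(\cdot,e)=K(e,\cdot)=\delta_e$. By Proposition 4(b) and countability, almost every $\Phi$ satisfies $K_\Phi(g,h)=0$ whenever $gh^{-1}\notin\mathrm{Rad}(\Gamma)$. This says that $\Phi(\lambda_g)\in L(\mathrm{Rad}(\Gamma))\lambda_g$ for all $g$.

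Suppose $\mathrm{Rad}(\Gamma)$ is trivial and $M$ is an invariant random subalgebra. Then $E_M$ is almost surely a multiplier. As above, $M=L(H)$ with $H=\{g:\lambda_g\in M\}$. This subgroup is a Borel equivariant function of $M$, so it is an invariant random subgroup. Point masses give the ISR property. ∎

### Proof of Theorem C

Let $N=B\rtimes\Gamma$, and let $\Delta:N\to N\,\bar\otimes\,L(\Gamma)$ be the dual coaction, $\Delta(bu_g)=bu_g\otimes\lambda_g$. Put
$$\widetilde K_M(g,h)=\|E_B(E_M(u_g)u_h^*)\|_2^2=(\tau\otimes\tau)\big(\Delta(E_M(u_g))\,(E_M(u_g)\otimes\lambda_h)^*\big).$$
This is positive definite by (7). Since $E_BE_M=E_B$, we have $\widetilde K_M(\cdot,e)=\widetilde K_M(e,\cdot)=\delta_e$. The map $M\mapsto\widetilde K_M$ is continuous and equivariant.

(1) The first assertion is Proposition 4 with $\Gamma_y$ trivial. If $M$ is amenable relative to $B$, Lemmas 5 and 3 give conjugates $M_n$ with $\|E_{M_n}(u_g)\|_2\to0$ for $g\ne e$. By $B$-bimodularity and density, $M_n\to B$.

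(2) By Proposition 4(a), $\widetilde K_M$ is supported on the diagonal. So $E_M(u_g)=z_gu_g$ with $z_g\in B$. For $b\in B$, bimodularity gives
$$bz_gu_g=E_M(bu_g)=E_M(u_g)\,u_g^*bu_g=z_gbu_g,$$
so $z_g$ is central. Idempotence of $E_M$ gives $z_g^2=z_g$, so $z_g$ is a projection. If $B$ is a factor, then $z_g\in\{0,1\}$ and $M=B\rtimes\{g:u_g\in M\}$.

For an invariant random intermediate subalgebra with law $\nu$, apply Proposition 4(b) to $\int\widetilde K_M\,d\nu(M)$. The integrand is nonnegative. So if $\mathrm{Rad}(\Gamma)$ is trivial, $\widetilde K_M$ is almost surely supported on the diagonal, and the argument for (2) applies. ∎
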